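\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\xin}{\xi_{\rm in}}
\newcommand{\uo}{u_{\rm out}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Generic Randomness of the Zero-Noise Limit\\ for the Stochastic 2D Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rough transport noise restores uniqueness for the planar Euler equations
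with unbounded vorticity. We prove that, for most initial conditions, removing
the noise does not select a solution. For a prevalent set of vorticities in
$L^p$, $2<p<\infty$, every limit of the laws is an atomless measure on
solutions of the deterministic, unforced equations. In weak $L^p$, with $p$
large, all limits are random for an open and dense set of initial conditions.
\end{abstract}

\section{Introduction}

The Euler equations of a planar ideal fluid,
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad
\omega(0)=\omega_0,
\end{equation}
with $K(x)=x^\perp/(2\pi|x|^2)$, have exactly one solution when $\omega_0$ is
integrable and bounded \cite{Yud}. If $\omega_0$ only belongs to $L^1\cap L^p$
with $p<\infty$, uniqueness may fail. This was shown by Vishik \cite{Vis} in
the presence of a force. It was recently shown without a force, for specially
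constructed data, by Choi \cite{Choi}, by Hou, Qin, Song and Zhang
\cite{H1,H2} and by Coiculescu \cite{Coi}.

Barbato, Flandoli and Morandin \cite{BFM} proved on a dyadic model that a
conservative multiplicative noise can remove such a lack of uniqueness. They
singled out the limit of vanishing noise as the basic problem left open. The
first half of this programme has since been carried out for (\ref{euler})
itself \cite{GL,CM,JL,BG}. Let $W$ be the Kraichnan field of spatial regularity
$\alpha\in(0,1)$. The equation
\begin{equation}\label{strat}
d\omega+u\cdot\nabla\omega\,dt+\sigma\circ dW\cdot\nabla\omega=0,\qquad
u=K*\omega,
\end{equation}
has a unique solution for every $\sigma>0$ and every $\omega_0$ in
$E_p:=L^1\cap\dot H^{-1}\cap L^p$, provided $\alpha\le1-1/p$.

This paper deals with the second half. We call \emph{zero-noise limit} any
limit point, as $\sigma\to0$, of the laws of the solutions of (\ref{strat}).
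Such limits exist and are concentrated on solutions of (\ref{euler}). The
question is whether they single out one solution. We denote by
$E_{p,\infty}$ the space defined as $E_p$, with weak $L^p$ in place of $L^p$. A
Borel subset of a Banach space is \emph{prevalent} if all its translates have
full measure for one compactly supported probability measure; this is the
infinite dimensional meaning of ``almost every'' \cite{HSY}. Our main result is:

\begin{theorem}\label{main}
(i) Let $2<p<\infty$ and $0<\alpha\le1-1/p$. For a prevalent set of
$\omega_0\in E_p$, every zero-noise limit, on every interval $[0,T]$, is a
measure without atoms.

(ii) Let $\bar p<\infty$ be large enough and $0<\alpha<1-1/\bar p$. For an open
and dense set of $\omega_0\in E_{\bar p,\infty}$, no zero-noise limit, on any
interval $[0,T]$, is a Dirac mass. For a dense $G_\delta$ set, all zero-noise
limits are without atoms.
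\end{theorem}

The proof is given in section \ref{sect Girsanov}. It rests on a local
criterion, Theorem \ref{local}, which also allows a vanishing viscosity: it is
enough that $\omega_0$ resemble one fixed profile near one point, up to a fixed
relative error. No symmetry is required, and nothing is assumed away from that
point.

Part (ii) implies that (\ref{euler}) has more than one solution for an open and
dense subset of $E_{\bar p,\infty}$, which seems to be new as well. In part (i),
prevalence cannot be replaced by Baire category. Bounded data are dense in
$E_p$, so Yudovich's theorem and compactness give uniqueness on a residual
subset of $E_p$; see \cite{Gal} for a result of this kind in the energy space.

Randomness that survives the removal of the noise is called spontaneous
stochasticity. The idea goes back to Lorenz \cite{Lor}. It is supported by
simulations \cite{BMEG}, and it has been proved for linear transport \cite{AF}
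and for discrete multiscale models \cite{MR}. For the equations of fluids it is
formulated as an open problem in \cite{FR}. The closest result we know is
\cite{ACM}, where the inviscid limit of Vishik's forced example is shown to
depend on small perturbations of the initial condition. We do not know of an
earlier proof for (\ref{strat}), even for a single $\omega_0$.

Our profile is a sequence of unstable vortices of decreasing size and increasing
strength, each of which sets off the next larger one. Cascades of this type are
the mechanism of \cite{Choi,H1,H2,Coi}. In particular, the kick given by a
non-radial moment of a saturated vortex appears in \cite{Coi}, and the second
angular mode of a two-layer vortex is used in \cite{H2}. Here, however, we
cannot prepare the perturbation, and the datum is known only approximately. A
fixed error is made at each of infinitely many scales, and these errors could
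add up and erase what the noise has done. To prevent this we place each vortex
off centre, in a quiet annulus of the next one. The map which gives the
orientation of one instability in terms of the previous one then has two
attracting fixed points. So the cascade transmits one bit, and corrects its own
errors. The Girsanov transform, which gave uniqueness in \cite{BFM}, shows here
that either value of the bit can be written at the scale of the noise, at a
cost independent of $\sigma$.

We do not prove that the laws converge along the whole family $\sigma\to0$, and
we do not treat the dyadic model itself.

\section{It\^o formulation}

The field $W$ is Brownian in time, and its spatial covariance has Fourier
transform $(1+|k|^2)^{-1-\alpha}(I-k\otimes k/|k|^2)$. We write
$W=\sum_ke_kW^k$, where $(e_k)$ is an orthonormal basis of the space
$\mathcal H$ of divergence free fields in $H^{1+\alpha}(\R^2)$, suitably
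normalized. One has
\begin{equation}\label{cov}
\sum_ke_k(x)\otimes e_k(x)=2c_\alpha I,\qquad
\sum_k|e_k(x)-e_k(y)|^2\le C|x-y|^{2\alpha}.
\end{equation}
With a viscosity $\nu\ge0$, the It\^o form of (\ref{strat}) is
\begin{equation}\label{ito}
d\omega+u\cdot\nabla\omega\,dt+\sigma\sum_ke_k\cdot\nabla\omega\,dW^k
=(\nu+c_\alpha\sigma^2)\Delta\omega\,dt.
\end{equation}
Let $\omega_0\in E_p$, $p>2$. For $\nu>0$ there is a unique variational
solution, and its $L^1$ and $L^p$ norms are almost surely nonincreasing. For
$\nu=0$ and $\alpha\le1-1/p$, strong existence and pathwise uniqueness hold in
the class
\[
L^\infty(\Omega\times[0,T];L^p)\cap
L^2(\Omega\times[0,T];\dot H^{-1}\cap\dot H^{-\alpha}),
\]
by \cite[Theorem 1.1]{BG}. The viscous solutions are bounded in this class, so
they converge in law to the inviscid one as $\nu\to0$.

Laws are taken on $C([0,T];\mathcal K)$, where $\mathcal K$ is the set of
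functions whose $L^1$ and $L^p$ norms do not exceed those of $\omega_0$, with
the weak topology of $L^p$. This set is compact and metrizable. On it $K*\omega$
is uniformly bounded and depends continuously on $\omega$, locally uniformly in
space. Hence the laws are tight for $\sigma,\nu\le1$, and their limits as
$\sigma,\nu\to0$ are concentrated on weak solutions of (\ref{euler}).

We identify points of the plane with complex numbers, so that $x^2$ and $\bar x$
make sense. The bracket $\langle\cdot,\cdot\rangle$ is bilinear, and $B_r$ is the
disc of radius $r$ about the origin. For every small $\gamma>0$ we construct in
section \ref{sect cascade} a function $\omega_*$, smooth outside the origin, with
$|\omega_*(x)|\le C|x|^{-\gamma}$. For $2<p<2/\gamma$, Lemma \ref{noisy step}
provides a number $\delta=\delta(p,\gamma)>0$.

\begin{definition}\label{def point}
A point $x_0$ is a \emph{cascade point} of $\omega_0$ if, for some $c>0$,
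\[
\limsup_{r\to0}\ r^{\gamma-2/p}\,
\big\|c^{-1}\omega_0(x_0+\cdot)-\omega_*\big\|_{L^p(B_r)}<\delta.
\]
\end{definition}

\begin{theorem}\label{local}
There is $\gamma_0>0$ with the following property. Let $0<\gamma\le\gamma_0$,
$2<p<2/\gamma$, $0<\alpha\le1-1/p$, and put $\alpha'=1-\alpha-\gamma/2>0$. Let
$\omega_0\in E_p$ and $T>0$. Let $\mathbb P$ be a limit of the laws of the
solutions of (\ref{ito}) along a sequence with $\sigma\to0$ and
$0\le\nu\le\sigma^{2/\alpha'}$.

(a) If $\omega_0$ has a cascade point, there are two disjoint closed sets of
$\mathbb P$-measure at least $c_*$, where $c_*>0$ depends only on
$\alpha,p,\gamma$.

(b) If $\omega_0$ has infinitely many cascade points, $\mathbb P$ has no atoms.
\end{theorem}

By a diagonal argument it is enough to prove this for $\nu>0$, which we assume
from now on. Fix a smooth radial probability density $J$ supported in
$B_{1/10}$, and let $J_\ell=\ell^{-2}J(\cdot/\ell)$. We shall observe the solution
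from a point which moves with the fluid at scale $\ell$.

\begin{lemma}\label{frame}
Let $dX=J_\ell*u(X)\,dt+\sigma\sum_kJ_\ell*e_k(X)\,dW^k$, and put
\[
U=u(X+\cdot)-J_\ell*u(X),\qquad \tilde e_k=e_k(X+\cdot)-J_\ell*e_k(X).
\]
For smooth $\varphi$, bounded with its derivatives, $\xi=\omega(X+\cdot)$
satisfies
\begin{multline}\label{moving}
d\langle\xi,\varphi\rangle=\Big\langle\xi,\,U\cdot\nabla\varphi+\nu\Delta\varphi
+\frac{\sigma^2}2\sum_k\tilde e_k\otimes\tilde e_k:\nabla^2\varphi\Big\rangle dt\\
+\sigma\sum_k\langle\xi,\tilde e_k\cdot\nabla\varphi\rangle\,dW^k.
\end{multline}
If $\varphi\ge0$, the same relation holds for $|\xi|^p$, with $\le$ in place of
$=$. All this remains true if a bounded, adapted, divergence free drift $h$ is
added to $u$, both in (\ref{ito}) and in the equation for $X$.
\end{lemma}

\begin{proof}
Apply It\^o's formula to a convex function of $\omega$ with bounded second
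derivative. By (\ref{cov}), the terms containing $\sigma^2|\nabla\omega|^2$
cancel, and the one containing $\nu|\nabla\omega|^2$ is nonpositive. By
approximation, $|\omega|^p$ is a subsolution of (\ref{ito}). Now test against
$\varphi(\cdot-x)$ and substitute $x=X$, using the It\^o--Wentzell formula
\cite{Kun}. The three second order terms add up to the square displayed in
(\ref{moving}).
\end{proof}

\section{Auxiliary linear equation}

In this section $(r,\phi)$ are polar coordinates centred at the point $-3$. Let
$\varrho$ be a smooth probability density supported in $[-1,1]$, and put
$\varrho_a(r)=(a\varsigma)^{-1}\varrho((r-a)/(a\varsigma))$ for a small
$\varsigma>0$. Fix $g_o\in C_c^\infty(4,5)$ with $\int rg_o\,dr=0$ and
$\int r^{-5}g_o\,dr\ne0$. Define $g$, vanishing for large $r$, by
\[
g'=-\tfrac32\varrho_1+\tfrac12\varrho_{\sqrt3}+\varsigma g_o'.
\]
Our vortex is $\bar\omega=g(r)$. It is a smoothed shielded Rankine vortex
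\cite{Fli,CFMS}, surrounded by a weak ring. Its velocity is
$\bar U=\Omega(r)(x+3)^\perp$, with $\Omega=r^{-2}\int_0^rg(t)t\,dt$. Both parts
have zero circulation, so $\Omega$ vanishes on $[2,4]$ and on $[5,\infty)$. In
particular $\bar\omega$ and $\bar U$ are supported in $\{1\le|x|\le8\}$.

The linearized operator is
$\mathcal Lw=-\bar U\cdot\nabla w-(K*w)\cdot\nabla\bar\omega$, and its transpose
is
\[
\cM\Phi=\Omega\,\partial_\phi\Phi-\Delta^{-1}(r^{-1}g'\,\partial_\phi\Phi).
\]
Let $\mathcal X_m$ be the space of $C^1$ functions on $\{r\le12\}$ of the form
$f(r)e^{im\phi}$. The operator $\cM$ is bounded on $\mathcal X_m$ and vanishes
on $\mathcal X_0$. For $m\ge1$ it acts on $\mathcal X_{\pm m}$ as $\pm iT_m$,
where
\[
T_mf(r)=m\Omega(r)f(r)+\frac12\int_0^\infty
\Big(\frac{\min(r,t)}{\max(r,t)}\Big)^mf(t)g'(t)\,dt.
\]

\begin{lemma}\label{spectrum}
For small $\varsigma$, $\cM$ has on $\mathcal X_2$ an algebraically simple
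eigenvalue $z=\mu(1+i\kappa)$, $\mu>0$, with a smooth eigenfunction
$\Phi_*=fe^{2i\phi}$. Apart from $z$ on $\mathcal X_2$ and $\bar z$ on
$\mathcal X_{-2}$, its spectrum on every $\mathcal X_m$ lies in
$\{\re<\mu/20\}$. The integrals $\int f^2g'dr$ and $\int r^2fg'dr$ are not zero,
and
\begin{equation}\label{gap}
\Phi_*=c_1(x+3)^2+c_2(\bar x+3)^{-2}\quad\text{on }B_1,\qquad c_1c_2\ne0.
\end{equation}
\end{lemma}

\begin{proof}
$T_m$ is a real multiplication plus a compact operator, so its non-real spectrum
consists of eigenvalues. Restriction to the support of $g'$ is injective on the
corresponding generalized eigenspaces. Conversely, an eigenfunction in
$L^2(|g'|dr)$ extends to a smooth one by the eigenvalue equation. So we may work
in $L^2(|g'|dr)$.

In this space, the interaction of each of the two thin layers with itself is
self-adjoint, since $g'$ has one sign there. The rest of the integral operator
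has Hilbert--Schmidt norm at most $C((2/3)^m+\sqrt\varsigma)$. This bounds the
imaginary part of every eigenvalue, and settles all $m$ larger than some $m_0$
independent of $\varsigma$.

For $m\le m_0$, rescale the two layers to $[-1,1]$. Then $T_m$ acts on
$L^2(\varrho)\oplus L^2(\varrho)\oplus L^2(|g_o'|)$, and it converges in norm as
$\varsigma\to0$. The limit is block triangular, with last diagonal block zero.
On the first two components it is a real multiplication on functions of mean
zero, while on constants it is one half of
\[
\begin{pmatrix}m-\frac32&\frac12\,3^{-m/2}\\[2pt]
-\frac32\,3^{-m/2}&\frac12\end{pmatrix}.
\]
The discriminant of this matrix is $(m-2)^2-3^{1-m}$, which is negative only for
$m=2$. The statements on the spectrum follow, with $\mu\to1/(4\sqrt3)$.

Let $\zeta=z/i$. For $2\le r\le4$ the eigenvalue equation gives
$f=c_1r^2+c_2r^{-2}$, with
\[
2\zeta c_2=\int_0^2t^2fg'\,dt,\qquad
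2\zeta c_1=\varsigma\int_4^5t^{-2}fg_o'\,dt.
\]
The first integral tends to $\frac32(f_2-f_1)$, where $(f_1,f_2)$ is an
eigenvector of the matrix. This is not zero, because the eigenvalue is not real.
Hence $c_2\ne0$ and $\int r^2fg'\ne0$. On $[4,5]$ we have $f=c_2t^{-2}+o(1)$, and
$\int t^{-4}g_o'=4\int t^{-5}g_o\ne0$. Hence $c_1\ne0$. Finally, $T_2$ is
symmetric for the bilinear form $\int f\tilde fg'dr$, so $f$ is also a left
eigenvector. The eigenvalue being simple, $\int f^2g'\ne0$.
\end{proof}

We fix such a $\varsigma$. The function $w_*=r^{-1}g'fe^{-2i\phi}$ satisfies
$\mathcal Lw_*=zw_*$. We normalize $f$ so that $\langle w_*,\Phi_*\rangle=1$, and
note that $\langle\bar w_*,\Phi_*\rangle=\langle\bar\omega,\Phi_*\rangle=0$.

\begin{lemma}\label{orbit}
There is a solution $\omega^1(s)$, $s\in\R$, of the Euler equations, with
velocity in $H^5$, such that
\[
\|\omega^1(s)-\bar\omega-2\re(e^{zs}w_*)\|_{C^1}\le Ce^{2\mu s},\qquad s\le0.
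\]
For $s\le0$ its support is within distance $Ce^{\mu s}$ of that of $\bar\omega$.
Its circulation and its first moments vanish.
\end{lemma}

\begin{proof}
We follow Grenier \cite{Gre}. Look for an approximate solution
\[
\bar\omega+\sum_{1\le l+l'\le k}e^{(lz+l'\bar z)s}w_{ll'},\qquad
w_{10}=w_*,\quad w_{01}=\bar w_*.
\]
For $l+l'\ge2$ one has to invert $lz+l'\bar z-\mathcal L$ on a smooth function of
zero mean and of angular mode $m=2(l'-l)$, supported in $\supp\nabla\bar\omega$.
On the $C^n$ functions of this mode and support, $\mathcal L$ is an imaginary
multiplication plus a compact operator. An eigenvalue off the imaginary axis has
an eigenfunction $r^{-1}g'\tilde fe^{im\phi}$, with $\tilde f$ an eigenfunction
of $T_{|m|}$. So there is no spectrum in $\{\re>\mu\}$, and the inversion is
possible.

The velocity of the approximate solution satisfies the Euler equations up to an
error $O(e^{(k+1)\mu s})$ in $H^5$. Take the exact solution which agrees with it
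at time $-n$. The $H^5$ norm $e$ of the difference of the velocities satisfies
\[
\dot e\le C_1e+Ce^2+C_k\exp((k+1)\mu s),\qquad s\le s_k,
\]
with $C_1$ independent of $k$. If $(k+1)\mu>C_1+1$, then
$e\le C\exp((k+1)\mu s)$ on a half line independent of $n$. Let $n\to\infty$, and
continue the limit for all times by the classical two dimensional theory. The
support is controlled because the radial velocity is $O(e^{\mu s})$. Circulation
and first moments are conserved, and they tend to zero as $s\to-\infty$.
\end{proof}

For $A=e^{i\theta-z\tau}$, let $\omega^A(s)$ be $\omega^1(s-\tau)$ rotated by the
angle $\theta/2$ about $-3$, and let $\omega^0=\bar\omega$. With
$y(s)=|A|e^{\mu s}$,
\[
\omega^A(s)=\bar\omega+2\re(Ae^{zs}w_*)+O(y^2)\qquad\text{for }y\le1.
\]
The quadrupole moment $\q(s)=\int\omega^1(s)\,x^2dx$ does not depend on the choice
of the origin, and that of $\omega^A$ is $e^{i\theta}\q(s-\tau)$. Symmetrizing
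the Biot--Savart kernel, one finds for any compactly supported vorticity $\xi$
\begin{equation}\label{sym}
\langle\xi,K*\xi\rangle=0,\qquad
|\langle\xi,(K*\xi)\cdot\nabla x^2\rangle|\le\|\xi\|_1^2.
\end{equation}
Together with Lemma \ref{spectrum}, this gives
\begin{equation}\label{quad}
|\dot\q|\le C,\qquad \q(s)=c_3e^{zs}+O(e^{2\mu s})\ \text{ for }s\le0,\qquad
c_3\ne0.
\end{equation}

The next lemma says that the unstable amplitude controls the whole perturbation.
The use of compactness in it is in the spirit of \cite{BGS}.

\begin{lemma}\label{slave}
There are $C_0,\eta_0>0$ with the following property. Let $\xi$ be a
rearrangement of $\bar\omega$, supported in $B_9$ and transported on $[s_0,s_1]$
by the divergence free field $K*\xi+F$. Let $y=|A|e^{\mu s}\le\eta_0$, and put
\[
D=\|\xi-\omega^A\|_2,\qquad a=\langle\xi-\omega^A,\Phi_*\rangle,\qquad
\mathsf f=\|F\|_{L^2(\supp\xi\,\cup\,\supp\omega^A)}.
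\]
Then
\begin{equation}\label{amp}
\dot a=za+\langle\xi,F\cdot\nabla\Phi_*\rangle+O((y+D)D).
\end{equation}
Let moreover $\m\le\eta_0$ be positive and continuous, with $e^{-\mu s/10}\m(s)$
nondecreasing. If $D(s_0)\le\m(s_0)$ and $|a|+\mathsf f\le\m$, then $D\le C_0\m$.
\end{lemma}

\begin{proof}
Put $d=\xi-\omega^A$. For $\Phi\in\mathcal X_m$, the two equations give
\begin{equation}\label{weak}
\frac d{ds}\langle d,\Phi\rangle=\langle d,\cM\Phi\rangle
+\langle\xi,F\cdot\nabla\Phi\rangle+O((y+D)D)\|\Phi\|_{C^1},
\end{equation}
which contains (\ref{amp}). Moreover $d$ is transported with the source
$-(K*d+F)\cdot\nabla\omega^A$, so that
\begin{equation}\label{l2}
\dot D\le C\|K*d\|_{L^2(\supp\omega^A)}+C\mathsf f.
\end{equation}
Convolution with $K$ is compact on $L^2(B_9)$. Hence, for any $\delta'>0$, there
are finitely many functions $\Phi_j$, each in some $\mathcal X_m$, with
\[
\|K*d\|_{L^2(B_9)}\le\delta'D+\sum_j|\langle d,\Phi_j\rangle|.
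\]
By Lemma \ref{spectrum}, $\Phi_j$ is a multiple of $\Phi_*$ or $\bar\Phi_*$ plus
a function $\Psi_j$ with $\|e^{t\cM}\Psi_j\|_{C^1}\le Ce^{\mu t/20}$. Let
$\mathsf x(s)=\sup_{[s_0,s]}D/\m$. Duhamel's formula in (\ref{weak}) gives
\[
|\langle d,\Phi_j\rangle|\le C_{\delta'}(1+\eta_0\mathsf x+\eta_0\mathsf x^2)\m.
\]
Since $\int_{s_0}^s\m\le10\,\m(s)/\mu$, integration of (\ref{l2}) yields
\[
\mathsf x\le C\delta'\mathsf x+C_{\delta'}(1+\eta_0\mathsf x+\eta_0\mathsf x^2).
\]
Choose $\delta'$ with $C\delta'\le1/2$, and then $\eta_0$ small. As $\mathsf x$ is
continuous and $\mathsf x(s_0)\le1$, it stays bounded.
\end{proof}

\section{Deterministic cascade}\label{sect cascade}

Let $a_1=c_1$ and $a_2=c_2/27$ be the coefficients of $x^2$ and $\bar x^2$ in the
Taylor expansion of (\ref{gap}). For $0<\rho<1$ put
\begin{equation}\label{Gamma}
\Gamma(\varphi)=z\int_\R e^{-\rho zs}
\big(a_1e^{i\varphi}\q(s)+a_2e^{-i\varphi}\,\overline{\q(s)}\big)\,ds
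=\Gamma_1e^{i\varphi}+\Gamma_2e^{-i\varphi}.
\end{equation}
By (\ref{quad}), the two-sided Laplace transforms of $\q$ and $\bar\q$ are
holomorphic on the strip $0<\re<\mu$, and they are not identically zero. So
$\Gamma_1\Gamma_2\ne0$ for all but countably many $\rho$. We fix such a
$\rho\le1/100$, small enough for Step 1 below. Where $\Gamma\ne0$, define
\[
\Theta(\varphi)=\arg\Gamma(\varphi)-\kappa\log|\Gamma(\varphi)|\pmod{2\pi}.
\]
Note that $\Theta(\varphi+\pi)=\Theta(\varphi)+\pi$.

\begin{lemma}\label{contract}
There is $\varphi_*$ with $\Gamma(\varphi_*)\ne0$ and $|\Theta'(\varphi_*)|<1$.
\end{lemma}

\begin{proof}
We have $\Theta'=\im(\Gamma'/\Gamma)-\kappa\re(\Gamma'/\Gamma)$. If
$|\Gamma_1|=|\Gamma_2|$, then $\Gamma'/\Gamma$ vanishes at a maximum of
$|\Gamma|$. Otherwise $\Gamma'/\Gamma$ describes a circle of positive radius,
because $\Gamma_1\Gamma_2\ne0$. Then $\Theta'$ is continuous and not constant.
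Its mean is the winding number $\pm1$ of $\Gamma$, so it takes values in
$(-1,1)$.
\end{proof}

Fix $0<\varkappa<1/2$ and $k_*<1$ such that $\Gamma\ne0$ and $|\Theta'|\le k_*$ on
$[\varphi_*-\varkappa,\varphi_*+\varkappa]$. Next we fix a large number $S$, as
required in Step 3. The last parameter is a small $\gamma>0$. We put
\[
\eps=\rho^{1/\gamma},\qquad L=\log(1/\eps),\qquad T_*=6L/\mu,
\]
\[
\theta_+=\Theta(\varphi_*)+4\kappa L,\qquad\theta_-=\theta_++\pi,\qquad
2\beta=\varphi_*-\theta_+,\qquad\Lambda=\eps e^{i\beta}.
\]
The profile of Definition \ref{def point} is
\[
\omega_*=\sum_{j\in\mathbb Z}\bar\omega_j,\qquad
\bar\omega_j(x)=\rho^{-j}\bar\omega(\Lambda^{-j}x).
\]
The velocities $\bar U_j=K*\bar\omega_j$ have disjoint supports. We have
$\omega_*(\Lambda x)=\rho^{-1}\omega_*(x)$ and $|\omega_*|\le C|x|^{-\gamma}$.

\begin{definition}
$\cF_\pm$ is the set of continuous $q:[0,T_*]\to\mathbb C$ for which there are
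$\tau\in[L/\mu,5L/\mu]$ and $\theta$ with $|\theta-\theta_\pm|\le\varkappa$, such
that
\begin{equation}\label{fired}
|q(s)-e^{i\theta}\q(s-\tau)|\le\eps^{1/10}\qquad\text{for }0\le s\le\tau+S.
\end{equation}
\end{definition}

These two sets are closed. They are also disjoint for small $\eps$. Indeed, let
(\ref{fired}) hold for $(\tau,\theta)$ and for $(\tau',\theta')$, with
$\tau\le\tau'$. Evaluate at $s=\tau-s_*$, with $s_*$ large and fixed. By
(\ref{quad}), $e^{i(\theta'-\theta)-z(\tau'-\tau)}$ is as close to $1$ as we
wish. So $\tau'$ is close to $\tau$, and then $\theta'$ is close to $\theta$.

We also need two controls. Let $h_*$ be the skew gradient of
$\frac i2fe^{-2i\phi}$ multiplied by a cutoff which equals $1$ for $r\le6$ and
$0$ for $r\ge7$. Then $-h_*\cdot\nabla\bar\omega=w_*$. Put
\[
h_\pm(s)=2\re(A_\pm e^{zs}h_*)\,\mathbf 1_{s\le1},\qquad
A_\pm=\exp\big(i\theta_\pm-5zL/(2\mu)\big),
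\]
so that $|A_\pm|=\eps^{5/2}$.

Let $2<p<2/\gamma$. We consider solutions of
\begin{equation}\label{limit}
\partial_s\omega+(u+h)\cdot\nabla\omega=0\ \text{ on }[0,T_*],\qquad
\omega(0)=\omega_*,
\end{equation}
where $u\in L^\infty W^{1,p}_{loc}$ is divergence free, has curl $\omega$, and
satisfies $|u|\le C(1+|x|)^{1-\gamma/2}$. Let $Z_0,Z_1$ be curves issued from the
origin, with
\begin{equation}\label{curves}
\dot Z_0=J*(u+h)(Z_0),\qquad\dot Z_1=J_\eps*(u+h)(Z_1).
\end{equation}
Fix a cutoff $\chi$ equal to $1$ on $B_{\eps^{-1/2}}$ and supported in
$B_{2\eps^{-1/2}}$. The quadrupole moments of two consecutive scales are
\begin{align*}
q_0(s)&=\int\omega(s,Z_0(s)+x)\,\chi(x)\,x^2dx,\\
q_1(s)&=\rho\int\omega(\rho s,Z_1(\rho s)+\Lambda x)\,\chi(x)\,x^2dx.
\end{align*}
The two situations of interest are:
\begin{itemize}
\item[(A)] $q_1\in\cF_\pm$, and $h$ is divergence free with, at all times,
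\begin{equation}\label{smallh}
\|h\|_2\le\eps^{4.4},\qquad\|h\|_\infty\le\eps^3,\qquad\|\nabla h\|_p\le1;
\end{equation}
\item[(B)] $h(s,x)=h_\pm(s,x-Z_0(s))$.
\end{itemize}
Our main technical result is the following. It concerns all solutions of
(\ref{limit}), which are not unique.

\begin{proposition}\label{step}
If $\gamma$ is small enough, then in both cases $q_0$ belongs to the interior of
$\cF_\pm$, with the same sign.
\end{proposition}

\begin{proof}
Unless otherwise stated, constants may depend on $\rho$, but not on $S$, $\eps$
or the solution. The symbol $o(1)$ refers to $\eps\to0$. In both cases
$\|h\|_2+\|h\|_\infty\le C\eps^{5/2}$.

By \cite{DL}, $\omega$ is transported by the measure preserving flow of $u+h$.
Let $\xi_j$ be the transport of $\bar\omega_j$, and let $\xin=\sum_{j\ge1}\xi_j$.
These functions have zero mean. Since $\|\xin\|_l\le C\eps^{2/l}$ for
$1\le l\le4$,
\begin{equation}\label{inner}
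\|\xin\|_1\le C\eps^2,\qquad\|K*\xin\|_\infty\le C\eps,\qquad
\|K*\xin\|_4\le C\eps^{3/2}.
\end{equation}
By the log-Lipschitz estimate, the series
$\uo=\sum_{j<0}(K*\xi_j-K*\xi_j(0))$ converges and grows sublinearly. By
Liouville's theorem, $u-K*(\xi_0+\xin)-\uo$ depends on time only. The statement
is invariant under time dependent translations. So, following an integral curve
of $u-K*(\xi_0+\xin)$ issued from the origin, we may assume that
\[
u=K*\xi_0+K*\xin+\uo.
\]

\emph{Step 1: the larger vortices stay at rest.} Let $\ell_j=\eps^j$ and
$\cB=\{1/2\le|x|\le9\}$. Put $w_j=\xi_j-\bar\omega_j$ and
\[
m_j=\rho^j\ell_j^{-1}\|w_j\|_2,\qquad\Sigma=\sum_{j<0}\rho^{-j}m_j,\qquad
\mathsf M=\int|x|\,|\xi_0+\xin-\bar\omega|\,dx.
\]
The $m_j$ are uniformly bounded. We claim that, on $[0,T_*]$,
\begin{equation}\label{incl}
\supp\xi_j\subset\ell_j\cB\ \ (j<0),\qquad
\supp(\xi_0+\xin)\cup\{Z_0,Z_1\}\subset B_{L^2},
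\end{equation}
that $|\nabla\uo|\le C\Sigma$ on $B_{2L^2}$, and that
\begin{equation}\label{Sigma}
\Sigma(s)\le\eps^{-1/20}\sup_{[0,s]}\big(\eps^3\mathsf M+\eps^2\|h\|_2\big)
\le\eps^{2.9}.
\end{equation}
By the sublinear growth of $u$, all but finitely many of the inclusions hold
throughout. It is therefore enough to assume them on $[0,s^*]$ and improve them.

Under (\ref{incl}) we have $|\nabla K*w_i|\le C\rho^{-i}m_i$ on $B_{\ell_i/4}$ for
$i<0$, which gives the bound on $\nabla\uo$. For $j\le i<0$, Young's inequality
gives
\[
\|K*w_i-K*w_i(0)\|_{L^2(B_{9\ell_j})}\le C\rho^{-i}m_i\ell_i\ell_j.
\]
On $\ell_j\cB$, $j<0$, we also have $|K*(\xi_0+\xin)|\le C\mathsf M\ell_j^{-2}$.
Since $w_j$ is transported with the source
$-(u+h-\bar U_j)\cdot\nabla\bar\omega_j$,
\[
\dot m_j\le C\ell_j^{-2}\|u+h-\bar U_j\|_{L^2(\ell_j\cB)}
\le C\big(\Sigma+\eps^3\mathsf M+\eps^2\|h\|_2\big),
\]
with $C$ independent of $\rho$. Summing,
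$\dot\Sigma\le C\rho(\Sigma+\eps^3\mathsf M+\eps^2\|h\|_2)$. We choose $\rho$ so
that $e^{C\rho T_*}\le\eps^{-1/20}$, a condition which does not involve $\eps$.
As $\mathsf M\le CL^2$, we obtain (\ref{Sigma}), and also $m_j\le\eps^{2.8}$.

Now $\|K*w_i\|_\infty\le C\rho^{-i}\ell_im_i^{1/2}$, so
$|u+h-\bar U_j|\le\eps\ell_j$ on $\ell_j\cB$. The field $\bar U_j$ vanishes on the
two shells $1/2\le|x|/\ell_j\le1$ and $8\le|x|/\ell_j\le9$, and no particle can
cross them in time $T_*$. In $B_{2L^2}$ the speed is at most $C$, and
$CT_*\ll L^2$. This improves (\ref{incl}) and proves the claim.

\emph{Step 2: the equation for the amplitude.} In case (A), let $(\tau,\theta)$
be parameters for $q_1$ in (\ref{fired}), and put $b=\eps^4e^{-\mu\rho\tau}$. In
case (B), put $b=\eps^{5/2}$. Thus $\eps^{4.05}\le b\le\eps^{2.5}$. Define $s_1$
and $\m$ by
\[
be^{\mu s_1}=\eps^{1.2},\qquad
\m(s)=\eps^{2.4}e^{\mu s/10}+\mathsf k\,be^{\mu s},
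\]
where $\mathsf k\ge1$ is a constant to be chosen. On $[0,s_1]$ we have
$\eps^{2.4}\le\m\le2\mathsf k\eps^{1.2}$.

We use Lemma \ref{slave} with $\xi=\xi_0$, $A=0$ and $F=K*\xin+\uo+h$. Assume
that, on some $[0,s^*]\subset[0,s_1]$,
\begin{equation}\label{boot}
|a|\le\m/2,\qquad\supp\xi_0\subset\cB,\qquad
\supp\xin\cup\{Z_0,Z_1\}\subset B_{\eps L^2}.
\end{equation}
On $\cB$ we have $|K*\xin|\le C\eps^3L^2$, so $\mathsf f\le C\eps^{2.5}\le\m/2$.
Hence $D\le C_0\m$. It follows that $|u+h-\bar U|\le C\eps^{1/2}$ on $\cB$, and
that $|u+h|\le C\eps$ on $B_{1/4}$. This improves the two inclusions in
(\ref{boot}). Moreover $\mathsf M\le C\m$, so that $\Sigma\le\eps^2\m$ by
(\ref{Sigma}).

Consider the moments $I_1=\int x\,\xin$ and $I_2=\int x^2\xin$, which vanish at
time zero. The field $K*\xi_0+\uo$ has norm at most $C\m$ in $C^1(B_{1/4})$.
Using (\ref{sym}), (\ref{inner}) and the zero mean of $\xin$, we get
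$|\dot I_1|\le C\eps^3L^2\m+C\eps^{4.5}$ and
\begin{equation}\label{moments}
|I_1|\le\eps^2\m,\qquad|\dot I_2|\le C\eps^4.
\end{equation}
Since $\bar U$ vanishes on the support of $\xin$, Taylor's formula gives
\begin{align*}
\langle\bar\omega,(K*\xin)\cdot\nabla\Phi_*\rangle
&=\langle\xin,\cM\Phi_*\rangle=z\langle\xin,\Phi_*\rangle\\
&=z(a_1I_2+a_2\bar I_2)+O(|I_1|+\eps^5L^6).
\end{align*}
Thus (\ref{amp}) becomes
\[
\dot a=za+z(a_1I_2+a_2\bar I_2)+\langle\bar\omega,h\cdot\nabla\Phi_*\rangle
+O(\eps^2\m+\m^2).
\]
We have
\[
\int_0^{s_1}e^{-\mu s}(\eps^2\m+\m^2)\,ds
\le C(\eps^{4.4}+\mathsf k\eps^2Lb+\mathsf k^2\eps^{1.2}b)=o(b).
\]
Therefore, on $[0,s^*]$,
\begin{equation}\label{seed}
e^{-zs}a(s)=\int_0^se^{-zt}
\big[z(a_1I_2+a_2\bar I_2)+\langle\bar\omega,h\cdot\nabla\Phi_*\rangle\big]dt+o(b).
\end{equation}

\emph{Step 3: the phase.} In case (B), the terms with $I_2$ contribute
$O(\eps^4L)=o(b)$. For $t\le1$ we have
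$\langle\bar\omega,h\cdot\nabla\Phi_*\rangle=A_\pm e^{zt}+O(b\eps L^2)$. So the
right-hand side of (\ref{seed}) equals $A_\pm\min(s,1)+o(b)$.

In case (A), the term with $h$ contributes $O(\eps^{4.4})=o(b)$. By
(\ref{boot}), the cutoff in $q_1$ selects exactly $\xin$. Hence
\[
I_2(t)=\rho^{-1}\eps^4e^{2i\beta}q_1(t/\rho)+2Z_1I_1,\qquad t\le\rho T_*.
\]
With $\varphi=\theta+2\beta$, it follows from (\ref{fired}) and (\ref{moments})
that
\begin{align*}
I_2(t)&=\rho^{-1}\eps^4e^{i\varphi}\q(t/\rho-\tau)+O(\eps^{4.1}),
&&t\le\rho(\tau+S),\\
|I_2(t)|&\le C\eps^4(1+t/\rho-\tau),&&t\ge\rho\tau,
\end{align*}
as long as $t\le s^*$. By (\ref{quad}), the right-hand side of (\ref{seed}) is
bounded by $Cb$.

In both cases the bound $Cb$ does not depend on $\mathsf k$. Taking
$\mathsf k=4C$ improves the first condition in (\ref{boot}). So (\ref{boot})
holds on all of $[0,s_1]$.

Put $A=e^{-zs_1}a(s_1)$ and write $A=e^{i\theta'-z\tau'}$. In case (B),
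$\theta'=\theta_\pm+o(1)$ and $\tau'=5L/(2\mu)+o(1)$. In case (A), we have
$\rho(\tau+S)\le s_1$, and the substitution $t=\rho(\tau+t')$ in (\ref{seed})
gives
\[
A=\eps^4e^{-z\rho\tau}\big(\Gamma(\varphi)+O(e^{-\rho\mu S/2})+o(1)\big).
\]
Here $\varphi$ is within $\varkappa$ of $\varphi_*$ or of $\varphi_*+\pi$,
according to the sign, so $\Gamma(\varphi)$ is bounded away from zero. Taking
logarithms,
\[
\tau'=\rho\tau+4L/\mu+O(1),\qquad
\theta'=\Theta(\varphi)+4\kappa L+O(e^{-\rho\mu S/2})+o(1).
\]
By the choice of $\theta_\pm$ and $\beta$,
\[
|\theta'-\theta_\pm|\le k_*\varkappa+O(e^{-\rho\mu S/2})+o(1).
\]
We fix $S$ so that the middle term is less than $(1-k_*)\varkappa/2$. Then, in
both cases,
\begin{equation}\label{newpar}
|\theta'-\theta_\pm|\le\varkappa,\qquad L/\mu\le\tau'\le5L/\mu.
\end{equation}

\emph{Step 4: saturation.} We now compare $\xi_0$ with $\omega^A$, and let
$y,D,a$ refer to this solution. On $[0,s_1]$ we have $D\le C\eps^{1.2}$. At time
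$s_1$, $y$ is comparable with $\eps^{1.2}$ and $|a|\le C\eps^{2.4}$. From now on
we only use the bound $\mathsf f\le C\eps^{1.5}$, which follows from
(\ref{inner}) and (\ref{Sigma}). Take the weight
\[
\m(s)=\eps^{1.1}e^{\mu(s-s_1)/10}+\eps^{0.2}y(s),
\]
and let $s_2$ be the time at which $y$ reaches a small constant
$\eta\le\eta_0$. On $[s_1,s_2]$ we have $\m\le C\eps^{0.2}$.

As long as $|a|\le\m/2$ and $\supp\xi_0\subset B_9$, Lemma \ref{slave} gives
$D\le C_0\m$, and (\ref{amp}) gives
\[
|a(s)|\le C\eps^{1.5}e^{\mu(s-s_1)}+C\int_{s_1}^se^{\mu(s-t)}(y\m+\m^2)\,dt
\le Cy(s)\big(\eps^{0.3}+\m(s)\big).
\]
This is at most $C(\eps^{0.1}+\eta)\m\le\m/4$ if $\eta$ is small. In the shell
$8\le|x|\le9$ the speed is at most $C(y+D)^{1/2}+C\eps$, and its time integral is
at most $C\eta^{1/2}+o(1)$. So both conditions persist, and $D\le C\eps^{0.2}$ on
$[0,s_2]$.

The interval $[s_2,\tau'+S]$ has length independent of $\eps$. On it the supports
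stay in a fixed disc and $\nabla\omega^A$ is bounded. The inequality (\ref{l2}),
with constants depending on $S$, then gives $D\le C_S\eps^{0.2}$.

By (\ref{incl}), the cutoff in $q_0$ selects exactly $\xi_0+\xin$. Hence, for
$s\le\tau'+S$,
\[
|q_0(s)-e^{i\theta'}\q(s-\tau')|
=\Big|\int(\xi_0-\omega^A+\xin)(x-Z_0)^2dx\Big|\le C_SL^6\eps^{0.2}.
\]
For small $\eps$ this is less than $\eps^{1/10}/2$. Together with (\ref{newpar}),
it proves the proposition.
\end{proof}

\section{Stability of the cascade}

From now on $\gamma$ is as in Proposition \ref{step}, and $2<p<2/\gamma$. Let
$x_0$ and $c$ be as in Definition \ref{def point}. We consider a solution of
(\ref{ito}) in which an adapted drift $h$ may be added to $u$. Put
$\ell_n=\eps^n$ and $\lambda_n=c\rho^{-n}$. Let $X^n$ be the process of Lemma
\ref{frame} with $\ell=\ell_n$, issued from $x_0$. We define
\[
\omega^{(n)}(s,x)=\lambda_n^{-1}\omega\big(s/\lambda_n,X^n(s/\lambda_n)+\Lambda^nx\big),
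\qquad q^{(n)}(s)=\int\omega^{(n)}\chi\,x^2dx,
\]
for $s\le T_*$. Vector fields are rescaled and rotated accordingly, and $h^{(n)}$
is the rescaled drift. In these variables (\ref{moving}) holds with $\sigma,\nu$
replaced by
\[
\sigma_n=\sigma\lambda_n^{-1/2}\ell_n^{\alpha-1}=c^{-1/2}\sigma\ell_n^{-\alpha'},
\qquad\nu_n=\nu\lambda_n^{-1}\ell_n^{-2}.
\]
By (\ref{cov}), $\sum_k|\tilde e_k(x)|^2\le C(1+|x|)^{2\alpha}$, uniformly in $n$.

\begin{lemma}\label{noisy step}
There is $\delta=\delta(p,\gamma)\in(0,1]$ with the following property. Let $x_0$
be a cascade point, let $n$ be larger than some $n_0(\omega_0,x_0)$, and assume
$\nu_n\le\sigma_n^2\le1$. Then, outside an event of probability at most
$C\sigma_n^2$, with $C=C(\alpha,p,\gamma)$:

(A) if $h^{(n)}$ satisfies (\ref{smallh}) almost surely, then
$q^{(n+1)}\in\cF_\pm$ implies $q^{(n)}\in\cF_\pm$;

(B) if $h^{(n)}=h_\pm$, then $q^{(n)}\in\cF_\pm$.
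\end{lemma}

\begin{proof}
By Definition \ref{def point} and the self-similarity of $\omega_*$, there is
$r_0>0$ such that
\begin{equation}\label{init}
\|\omega^{(n)}(0)-\omega_*\|_{L^p(B_r)}\le\delta r^{2/p-\gamma},\qquad
r\le r_0/\ell_n.
\end{equation}

\emph{A local bound.} For $R\ge1$ let
\[
\psi(x)=(R^2+|x|^2)^{-1+\gamma p/4},\qquad
\mathcal I(s)=\int|\omega^{(n)}(s)|^p\psi\,dx.
\]
Summing (\ref{init}) over dyadic annuli, and using $\omega_0\in L^p$ for
$|x|\ge r_0/\ell_n$, we obtain
\[
\mathcal I(0)\le CR^{-\gamma p/2}+C(\omega_0,x_0)\,\ell_n^{\gamma p/2}.
\]
While $\mathcal I\le1$, we have
$\|\omega^{(n)}\|_{L^p(B_r)}\le Cr^{2/p-\gamma/2}$ for $r\ge R$. Split the
Biot--Savart integral at the radius $2(R+|x|)$. H\"older's inequality inside, and
a dyadic sum outside, show that the total velocity in the moving frame satisfies
\begin{equation}\label{growth}
|U(x)|\le C(R+|x|)^{1-\gamma/2},
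\end{equation}
with $C$ independent of $R$. It is also bounded in $W^{1,p}_{loc}$, by elliptic
regularity.

Since $|\nabla^k\psi|\le C(R+|x|)^{-k}\psi$ for $k=1,2$, Lemma \ref{frame} gives
\[
d\mathcal I\le C(R^{-\gamma/2}+\sigma_n^2)\,ds+dM,\qquad d[M]\le C\sigma_n^2\,ds,
\]
as long as $\mathcal I\le1$. Fix $R$, depending only on $p$ and $\gamma$, so that
$CR^{-\gamma p/2}+CT_*R^{-\gamma/2}\le1/4$. For large $n$, Doob's inequality shows
that $\mathcal I\le1$ on $[0,T_*]$, outside an event of probability at most
$C\sigma_n^2$.

\emph{A deterministic statement.} Let $(\varphi_k)_{k\ge1}$ be smooth compactly
supported functions, dense in $C^1_c$. Consider triples $(\xi,h,Z)$ on $[0,T_*]$
as follows. The path $\xi$ is weakly continuous, with $\int|\xi|^p\psi\le1$. The
field $h$ either satisfies (\ref{smallh}) or equals $h_\pm$. The curve $Z$ is
continuous. Let $U$ be the field with $J*U(0)=0$ such that $U-h$ is divergence
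free, has curl $\xi$ and grows sublinearly. It satisfies (\ref{growth}). Define
$q_0,q_1$ as in section \ref{sect cascade}, with $Z_0=0$ and $Z_1=Z$. Put
\begin{align*}
E_0&=\sup_s\Big|Z(s)-\int_0^sJ_\eps*U(Z)\,dt\Big|,\\
E_k&=\sup_s\Big|\langle\xi(s)-\omega_*,\varphi_k\rangle
-\int_0^s\langle\xi,U\cdot\nabla\varphi_k\rangle\,dt\Big|,\qquad k\ge1.
\end{align*}
We claim that there is $k_0$ such that, if $E_k\le1/k_0$ for all $k\le k_0$, then
in the situations (A) and (B) of section \ref{sect cascade} we have
$q_0\in\cF_\pm$.

Suppose not, and take a sequence of counterexamples with $k_0\to\infty$, all of
the same type and sign. The functions $\langle\xi,\varphi_k\rangle$ and $Z$ are
uniformly Lipschitz and bounded, up to errors which tend to zero. Along a
subsequence, $Z$ converges uniformly, and $\xi$ converges weakly in $L^p_{loc}$,
uniformly in time. Also $U$ and $h$ converge weakly star in
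$L^\infty W^{1,p}_{loc}$. The embedding of $W^{1,p}$ in $L^{p'}$ is locally
compact, so the products $\xi U$ pass to the limit. The limit solves
(\ref{limit}) and (\ref{curves}), and $q_0,q_1$ converge uniformly. Conditions
(A) and (B) are closed. By Proposition \ref{step}, the limit of $q_0$ is in the
interior of $\cF_\pm$, a contradiction.

\emph{Conclusion.} Apply the claim to $\xi=\omega^{(n)}$, $h=h^{(n)}$, and the
rescaled difference $Z$ of $X^{n+1}$ and $X^n$. Then $q_0=q^{(n)}$ and
$q_1=q^{(n+1)}$. Stop when $\mathcal I$ reaches $1$. By (\ref{init}) and
(\ref{moving}), each $E_k$ with $1\le k\le k_0$ is at most
$C\delta+C\sigma_n^2$ plus the supremum of a martingale of variance at most
$C\sigma_n^2$. The coefficients of the equation for $Z$ grow at most linearly.
So $E_0$ is also the supremum of a martingale of variance at most $C\sigma_n^2$.
The constant in front of $\delta$ depends only on $p$, $\gamma$ and $k_0$. We
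choose $\delta$ with $C\delta\le1/(2k_0)$, and conclude by Doob's inequality.
\end{proof}

\section{Girsanov transform}\label{sect Girsanov}

The effective intensity $\sigma_n$ grows geometrically with $n$. At the last
scale where it is small, the noise can imitate either of the controls $h_\pm$ at
a bounded cost. At the larger scales the probabilities of error are summable.

\subsection{Proof of Theorem \ref{local}}

Let $P$ be the underlying probability, and let $x_0$ be a cascade point. Fix
$n_1\ge n_0$ so large that $T_*/\lambda_{n_1}\le T$ and
$\lambda_{n_1}\ge c^{1/\alpha'}$. Given a small $\sigma_*>0$, let $N=N(\sigma)$ be
the largest integer with $\sigma_N\le\sigma_*$. Then $\sigma_N>\eps\sigma_*$, and
$N\to\infty$ as $\sigma\to0$. For $n_1\le n\le N$, the assumption on $\nu$ gives
\[
\nu_n\le\lambda_n^{-1}c^{1/\alpha'}\sigma_n^{2/\alpha'}\le\sigma_n^2.
\]

Choose a sign, and let $h$ be the adapted field with $h^{(N)}=h_\pm$. It acts
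during the time $1/\lambda_N$, has size $O(\lambda_N\ell_N)$, and is supported
within distance $10\ell_N$ of $X^N$. Let
$M=\sigma^{-1}\int\langle h,dW\rangle_{\mathcal H}$. By scaling,
\begin{equation}\label{cost}
[M]_T=\sigma^{-2}\int_0^T\|h\|_{\mathcal H}^2\,dt
\le C\sigma^{-2}\lambda_N\ell_N^{2-2\alpha}=C\sigma_N^{-2}\le H,
\end{equation}
where $H=C(\eps\sigma_*)^{-2}$ depends neither on $\sigma$ nor on the cascade
point. Define
\[
\frac{dQ}{dP}=\mathcal E=\exp\big(M_T-\tfrac12[M]_T\big),\qquad
E^P[\mathcal E^2]\le e^H.
\]
By Girsanov's theorem, $W-\sigma^{-1}\int h\,dt$ is a Kraichnan field under $Q$.
With respect to it, $\omega$ and the processes $X^n$ satisfy their equations
with the additional drift $h$.

For $n=N-k$, $k\ge1$, the field $h^{(n)}$ has size $O(\eps^{5/2}(\eps/\rho)^k)$ and
lives at the scale $\eps^k$. Since $\rho=\eps^\gamma\ge\eps^{2/p}$, it satisfies
(\ref{smallh}) when $\gamma$ is small. We apply Lemma \ref{noisy step} under $Q$,
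using part (B) for $n=N$ and part (A) for $n=N-1,\dots,n_1$. We obtain
\begin{equation}\label{bit}
Q\big(q^{(n_1)}\notin\cF_\pm\big)\le C\sum_{n\le N}\sigma_n^2\le C_2\sigma_*^2,
\end{equation}
with $C_2=C_2(\alpha,p,\gamma)$.

Let $\hat q(\omega)$ be defined as $q^{(n_1)}$, with $X^{n_1}$ replaced by the
solution of $\dot X=J_{\ell_{n_1}}*u(X)$, $X(0)=x_0$. This equation has uniformly
Lipschitz coefficients, so $\hat q$ is a continuous map on
$C([0,T];\mathcal K)$. By Gronwall's lemma,
\begin{equation}\label{close}
\sup_s|q^{(n_1)}-\hat q(\omega)|\to0\quad\text{in probability as }\sigma\to0.
\end{equation}
This holds under $P$, and hence under $Q$, since the density is bounded in $L^2$.

\emph{Proof of (a).} Take $C_2\sigma_*^2\le1/2$. By (\ref{bit}) and the
Cauchy--Schwarz inequality,
\[
P\big(q^{(n_1)}\in\cF_\pm\big)\ge e^{-H}Q\big(q^{(n_1)}\in\cF_\pm\big)^2
\ge e^{-H}/4,
\]
for both signs and all small $\sigma$. By (\ref{close}), each of the disjoint
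closed sets $\{\hat q\in\cF_+\}$ and $\{\hat q\in\cF_-\}$ has $\mathbb P$-measure
at least $c_*=e^{-H}/4$.

\emph{Proof of (b).} Fix a path $\omega^\circ$, a small $\sigma_*$, and $k$
distinct cascade points. We mark with an index $i\le k$ the objects attached to
the $i$-th point. Choose the $i$-th sign so that
$\hat q_i(\omega^\circ)\notin\cF_\pm$. There is an open neighbourhood $O$ of
$\omega^\circ$ on which every $\hat q_i$ keeps a positive distance from the chosen
set. By (\ref{bit}) and (\ref{close}),
\[
\limsup_{\sigma\to0}Q_i(\omega\in O)\le C_2\sigma_*^2.
\]

The densities $\mathcal E_i$ are asymptotically uncorrelated. Indeed, $u$ is
bounded and the controls act for a time which tends to zero. So, with probability
tending to one, the supports of $h_i$ and $h_j$, $i\ne j$, stay at a fixed
positive distance. The kernel of $(1-\Delta)^{1+\alpha}$ is bounded away from the
diagonal. On this event, therefore,
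$|\langle h_i,h_j\rangle_{\mathcal H}|\le C\|h_i\|_1\|h_j\|_1$. At each point,
\[
\sigma^{-2}\int_0^T\|h\|_1^2\,dt\le C\sigma^{-2}\lambda_N\ell_N^6
=C\sigma_N^{-2}\ell_N^{4+2\alpha}\to0.
\]
Hence $[M_i,M_j]_T\to0$ in probability, and it is bounded by $H$. The product
$\mathcal E_i\mathcal E_j$ equals $\exp[M_i,M_j]_T$ times the stochastic
exponential of $M_i+M_j$, which has mean one and is bounded in $L^2$. Thus
$E^P[\mathcal E_i\mathcal E_j]\to1$.

Finally,
\[
P(\omega\in O)\le\frac1k\sum_{i\le k}Q_i(\omega\in O)
+\Big\|\frac1k\sum_{i\le k}\mathcal E_i-1\Big\|_{L^2(P)}.
\]
Since $O$ is open, we obtain in the limit
\[
\mathbb P(\{\omega^\circ\})\le C_2\sigma_*^2+(e^H/k)^{1/2}.
\]
Let $k\to\infty$ and then $\sigma_*\to0$. \qed

\subsection{Proof of Theorem \ref{main}}

Let $\omega_*^+=\sum_{j\ge0}\bar\omega_j$. This function is smooth outside the
origin and agrees with $\omega_*$ on $B_1$. It has compact support, and so does
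its velocity, which is bounded. Thus it belongs to $E_p$ for $p<2/\gamma$, and to
$E_{2/\gamma,\infty}$.

If $v\in L^p$ and $x_0$ is a Lebesgue point of $|v|^p$, then
$r^{\gamma-2/p}\|v(x_0+\cdot)\|_{L^p(B_r)}=O(r^\gamma)$. Consequently,
\begin{equation}\label{add}
x_0\text{ is a cascade point of }v+c\,\omega_*^+(\cdot-x_0)
\text{ for every }c>0.
\end{equation}
Let $G_k$ be the set of data with at least $k$ cascade points.

\emph{Proof of (i).} Choose $\gamma\le\gamma_0$ with $\gamma<2/p$. The set $G_k$
is a countable union of closed subsets of $E_p$. To see this, restrict the
points, their mutual distances and the constants $c$ to compact ranges, and
require a bound $\delta-1/l$ for all $r\le1/l$. So $G=\bigcap_kG_k$ is a Borel
set.

Let $x_1,x_2,\dots$ be independent and uniform in $B_1$, and put
\[
\zeta=\sum_{i\ge1}2^{-i}\omega_*^+(\cdot-x_i).
\]
The law of $\zeta$ has compact support in $E_p$. Fix any $v\in E_p$. The point
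$x_i$ is independent of $v+\zeta-2^{-i}\omega_*^+(\cdot-x_i)$, so it is almost
surely a Lebesgue point of the $p$-th power of its modulus. By (\ref{add}),
$v+\zeta\in G$ almost surely. Hence $G$ is prevalent, and Theorem \ref{local}(b)
applies to its elements.

\emph{Proof of (ii).} Let $\bar p\ge\max(2/\gamma_0,3)$ and $\gamma=2/\bar p$.
Choose $p\in(2,\bar p)$ with $\alpha\le1-1/p$. Then
$E_{\bar p,\infty}\subset E_p$, and
\[
r^{\gamma-2/p}\|v(x_0+\cdot)\|_{L^p(B_r)}\le C\|v\|_{L^{\bar p,\infty}}
\]
for all $v$, $x_0$ and $r$. The inequality in Definition \ref{def point} is
strict, so $G_k$ is open in $E_{\bar p,\infty}$. It is also dense: add to a given
datum small multiples of $\omega_*^+$ at $k$ distinct Lebesgue points, and use
(\ref{add}). Theorem \ref{local}(a) applies on the open and dense set $G_1$, and
Theorem \ref{local}(b) applies on the dense $G_\delta$ set $\bigcap_kG_k$. \qed

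\begin{thebibliography}{99}

\bibitem{ACM} D. Albritton, M. Colombo, G. Mescolini, \emph{Vanishing viscosity
non-unique solutions to the forced 2D Euler equations}, arXiv:2507.19257.

\bibitem{AF} S. Attanasio, F. Flandoli, \emph{Zero-noise solutions of linear
transport equations without uniqueness: an example}, C. R. Math. Acad. Sci. Paris
347 (2009).

\bibitem{BG} M. Bagnara, L. Galeati, \emph{Refined uniqueness results for 2D
Euler and gSQG with rough Kraichnan noise}, arXiv:2601.05982.

\bibitem{BMEG} D. Bandak, A. A. Mailybaev, G. L. Eyink, N. Goldenfeld,
\emph{Spontaneous stochasticity amplifies even thermal noise to the largest scales
of turbulence in a few eddy turnover times}, Phys. Rev. Lett. 132 (2024).

\bibitem{BFM} D. Barbato, F. Flandoli, F. Morandin, \emph{Uniqueness for a
stochastic inviscid dyadic model}, Proc. Amer. Math. Soc. 138 (2010);
arXiv:0910.4974.

\bibitem{BGS} C. Bardos, Y. Guo, W. Strauss, \emph{Stable and unstable ideal
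plane flows}, Chinese Ann. Math. Ser. B 23 (2002).

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera, \emph{A proof of
Vishik's nonuniqueness theorem for the forced 2D Euler equation},
arXiv:2404.15995.

\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible
Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{CM} M. Coghi, M. Maurelli, \emph{Existence and uniqueness by Kraichnan
noise for 2D Euler equations with unbounded vorticity}, arXiv:2308.03216.

\bibitem{Coi} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the
unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$}, Parts
I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations,
transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{FR} F. Flandoli, M. Rehmeier, \emph{Remarks on regularization by noise,
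convex integration and spontaneous stochasticity}, arXiv:2402.16525.

\bibitem{Fli} G. R. Flierl, \emph{On the instability of geostrophic vortices},
J. Fluid Mech. 197 (1988).

\bibitem{Gal} L. Galeati, \emph{The 2D Euler equations are well-posed for generic
initial data in $L^2$}, arXiv:2604.14100.

\bibitem{GL} L. Galeati, D. Luo, \emph{Weak well-posedness by transport noise for
a class of 2D fluid dynamics equations}, arXiv:2305.08761.

\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl
equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{H1} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{Nonuniqueness of the 2D
Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{H2} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{A sharp
uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler
equations}, arXiv:2610.40552.

\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, \emph{Prevalence: a
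translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull.
Amer. Math. Soc. 27 (1992).

\bibitem{JL} S. Jiao, D. Luo, \emph{On the pathwise uniqueness of stochastic 2D
Euler equations with Kraichnan noise and $L^p$-data}, arXiv:2406.07167.

\bibitem{Kun} H. Kunita, \emph{Stochastic Flows and Stochastic Differential
Equations}, Cambridge University Press, 1990.

\bibitem{Lor} E. N. Lorenz, \emph{The predictability of a flow which possesses
many scales of motion}, Tellus 21 (1969).

\bibitem{MR} A. A. Mailybaev, A. Raibekas, \emph{Spontaneously stochastic
Arnold's cat}, Arnold Math. J. 9 (2023).

\bibitem{Vis} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy
problem for the Euler equations of an ideal incompressible fluid. Part I},
arXiv:1805.09426.

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flows of an ideal
incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

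\end{thebibliography}

\end{document}
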